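\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathsf{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rc}{rc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{The Kadison--Singer problem for Hilbert $C^*$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kadison--Singer problem, the paving conjecture and the Feichtinger conjecture for Hilbert $C^*$-modules, with partitions of the index set replaced by partitions of unity. Over a $\sigma$-unital commutative $C^*$-algebra $C_0(\Omega)$, each of the three statements is true if and only if $\Omega$ has finite covering dimension. Over $M_k(C(\Omega))$, the number of pieces needed for a paving of fixed quality has the exact order $1+\sqrt{(\dim\Omega)/k}$. For simple Villadsen algebras with a solid seed space, the paving and Feichtinger properties are equivalent to finiteness of the radius of comparison. The upper bounds come from a parametrized form of the Marcus--Spielman--Srivastava theorem, which we prove by estimating the Morse index of an explicit potential.
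\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a $C^*$-algebra, let $e$ be the unit of its multiplier algebra $M(\A)$, and let $X$ be a right Hilbert $\A$-module with multiplier module $M(X)$. Consider a sequence $(x_n)_n$ in $M(X)$ such that, for some $A,B>0$,
$$
A\la x,x\ra\le\sum_{n=1}^\infty\la x,x_n\ra\la x_n,x\ra\le B\la x,x\ra,\quad\forall x\in X,
$$
with convergence in norm. It is a \emph{frame} for $X$ if all $x_n$ lie in $X$ (Frank and Larson \cite{FL}), and an \emph{outer frame} otherwise (Aramba\v si\'c and Baki\'c \cite{AB}). It is \emph{Parseval} if $A=B=1$. In both cases the analysis operator $U:X\to\ell^2(\A)$, $Ux=(\la x_n,x\ra)_n$, is adjointable \cite[Theorem~2.1, Proposition~3.6]{AB}. Hence the Gram matrix $UU^*=(\la x_n,x_m\ra)_{n,m}$ belongs to the algebra $\mathbb B(\ell^2(\A))$ of adjointable operators.

We write $\D(\A)=\ell^\infty(M(\A))$ for the subalgebra of diagonal operators and $E$ for the conditional expectation onto it. A finite or infinite matrix $T$ over $M(\A)$ will be called \emph{admissible} if it is a self-adjoint contraction with $E(T)=0$.

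In \cite{AB} the theory of duals, perturbations and extensions of frames is carried over from Hilbert spaces to modules. Here we ask the same question for the following results.

\begin{remark}\label{classical}
Let $\A=\mathbb C$.
\begin{itemize}
\item[(a)] Each pure state of $\ell^\infty$ has a unique state extension to $\mathbb B(\ell^2)$.
\item[(b)] For each admissible $T$ and $\eps>0$ there are finitely many diagonal projections $p_c$ with sum $I$ and $\|p_cTp_c\|\le\eps$.
\item[(c)] Each frame with $\inf_n\|x_n\|>0$ is a finite union of Riesz sequences.
\end{itemize}
These are the problem of Kadison and Singer \cite{KS}, the paving conjecture of Anderson \cite{An}, and the Feichtinger conjecture \cite{CCLV}. They were shown to be equivalent in \cite{An,CT}, and were proved by Marcus, Spielman and Srivastava \cite{MSS}.
\end{remark}

We call $(y_n)_n$ in $M(X)$ a \emph{Riesz sequence} with bounds $A,B>0$ if
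$$
A\sum_n\la y_na_n,y_na_n\ra\le\Big\la\sum_ny_na_n,\sum_ny_na_n\Big\ra\le B\sum_n\la y_na_n,y_na_n\ra
$$
for all finitely supported sequences $(a_n)_n$ in $\A$. As in \cite{FL}, the elements $\la y_n,y_n\ra$ need not be invertible. Let $e^{(n)}$ denote the canonical vectors of $M(\ell^2(\A))$. Each admissible $T\in\mathbb B(\ell^2(\A))$ gives a Parseval frame or outer frame for $\ell^2(\A)$, namely
\begin{equation}\label{frameT}
x_n^\pm=\Big(\frac{I\pm T}2\Big)^{1/2}e^{(n)},\qquad\text{with }\la x_n^\pm,x_n^\pm\ra=\frac e2 .
\end{equation}
This is a form of the dilation used in \cite{CEKP}. It shows that partitions of $\mathbb N$ are too rigid for modules.

\begin{example}
Let $\A=C[0,1]$. For each $N$ choose functions $f_{ij}$, $1\le i<j\le N$, which are positive, have norm one, and have disjoint supports. Put $f_{ji}=f_{ij}$ and $f_{ii}=0$, and let $T$ be the direct sum over $N$ of the matrices $(f_{ij})$. Any finite partition of $\mathbb N$ puts two indices $i,j$ of some summand in the same class. At a point where $f_{ij}=1$ we have $x_i^-+x_j^-=0$. So the frame \eqref{frameT} is not a finite union of Riesz sequences.
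\end{example}

The partition must therefore be allowed to have coefficients in the algebra.

\begin{definition}
A \emph{partition of unity} is a family of positive elements $h_c=(h_{c,n})_n$ of $\D(\A)$, $c=1,\dots,r$, with $\sum_ch_c^2=I$. It is an \emph{$(r,\eps)$-paving} of an admissible $T$ if
$$
-\eps h_c^2\le h_cTh_c\le\eps h_c^2,\quad c=1,\dots,r.
$$
It \emph{splits $(x_n)_n$ into $r$ Riesz sequences} if each $(x_nh_{c,n})_n$ is a Riesz sequence. We consider three properties of $\A$.
\begin{itemize}
\item[(KS)] Each pure state of $\D(\A)$ has a unique state extension to $\mathbb B(\ell^2(\A))$.
\item[(P)] For each $\eps>0$, each admissible $T\in\mathbb B(\ell^2(\A))$ has an $(r,\eps)$-paving for some $r$.
\item[(F)] Each frame or outer frame for a Hilbert $\A$-module such that $\la x_n,x_n\ra\ge\delta e$ for some $\delta>0$ and all $n$ splits into finitely many Riesz sequences.
\end{itemize}
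For unital $\A$, the \emph{paving number} $r_\A(\eps)\in\mathbb N\cup\{\infty\}$ is the least $r$ such that all finite admissible matrices over $\A$ have $(r,\eps)$-pavings.
\end{definition}

The pieces $(x_nh_{c,n})_n$ together have the same frame operator as $(x_n)_n$. For $\A=\mathbb C$, passing to the supports of the $h_c$ recovers Remark~\ref{classical}. If $\A$ is non-unital, the condition $\la x_n,x_n\ra\ge\delta e$ forces $x_n\notin X$, so that (F) is a statement about outer frames.

Our results are arranged in four sections. Section~2 contains the elementary relations between the three properties.

In Section~3 we prove the main tool, Theorem~\ref{param}. A continuous family of scalar admissible matrices over a $d$-dimensional compact space can be paved continuously with $O(m\eps^{-6})$ classes, leaving out at most $d/m$ indices at each point. Neither number depends on the size of the matrices.

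In Section~4 we show that $r_\A(\eps)$ has the exact order $1+\sqrt{d/k}$ for $\A=M_k(C(\Omega))$ and $d=\dim\Omega$ (Theorem~\ref{sharp}). We deduce that for $\sigma$-unital $C_0(\Omega)$ each of (KS), (P) and (F) is equivalent to $\dim\Omega<\infty$ (Theorem~\ref{main}).

In Section~5 we treat simple Villadsen algebras, for which (P) and (F) hold exactly when the radius of comparison is finite (Theorem~\ref{vill}). In particular, all three properties can fail for a simple, separable, unital, nuclear $C^*$-algebra. We do not characterize them for arbitrary $C^*$-algebras.

Let us indicate what is taken from earlier work. Gluing the pavings of \cite{MSS} along an open cover gives $r_\A(\eps)=O_\eps(d+1)$ for $M_k(C(\Omega))$ in a routine way. That bound gives neither the square root nor the gain from $k$, and it is of no use for Villadsen algebras. Proofs of the Kadison--Singer theorem by descent along directions of negative curvature of a matrix potential are due to Ezeunala and Jiang \cite{EJ} and Kathuria \cite{Ka}; see also \cite{JSS}, and \cite{Walk} for an explicit potential and further references. We borrow this strategy, together with the comparison of variables and constraints that goes back to Beck and Fiala \cite{BF}. What is needed here in addition is a potential for paving whose Morse index grows with the number of unassigned indices. Paving in von Neumann algebras is studied in \cite{PV}, and selection theorems for modules over finite-dimensional algebras in \cite{Ta}. The radius of comparison is related to a different averaging problem, the uniform Dixmier property, in \cite{ART}.

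Throughout, spaces are Hausdorff and $\dim$ is covering dimension. We use two classical facts about a compact space $\Omega$ \cite[Chapter~3]{Pe}.
\begin{itemize}
\item[(D1)] If $\dim\Omega\le d$, the nowhere vanishing maps are dense in $C(\Omega,\mathbb R^{d+1})$.
\item[(D2)] If $\dim\Omega\ge n$, there is a continuous map $Z$ from $\Omega$ to the closed $n$-ball such that every continuous map $Z'$ from $\Omega$ to that ball agrees with $Z$ at some point.
\end{itemize}
In (D2) one takes an essential map, which exists by Alexandroff's theorem. If $Z'$ never agreed with $Z$, the rays from $Z'(t)$ through $Z(t)$ would give a map of $\Omega$ into the sphere $S^{n-1}$ extending the restriction of $Z$ to $Z^{-1}(S^{n-1})$.

\section{Pavings, Riesz sequences and pure states}

We first pass from finite to infinite matrices.

\begin{lemma}\label{infinite}
Let $\A$ be unital and $r=r_\A(\eps)<\infty$. Then each admissible $T\in\mathbb B(\ell^2(\A))$ has a $(2r,2\eps)$-paving.
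\end{lemma}
\begin{proof}
The columns of $T$ lie in $\ell^2(\A)$. So we can divide $\mathbb N$ into consecutive finite intervals, with coordinate projections $p_1,p_2,\dots$, such that
$$\|(I-p_1-\dots-p_{j+1})Tp_j\|\le2^{-j-1}\eps,\quad\forall j\in\mathbb N.$$
Let $j$ run over the integers of one parity and put $p=\sum_jp_j$. Then $\|pTp-\sum_jp_jTp_j\|\le\eps$. Direct sums of $(r,\eps)$-pavings of the blocks $p_jTp_j$ give positive diagonal $h_1,\dots,h_r$ with $\sum_ch_c^2=p$ and $\pm h_cTh_c\le2\eps h_c^2$. Now use both parities.
\end{proof}

\begin{prop}\label{positive}
Property \textup{(P)} implies \textup{(F)}. If $\A$ is commutative, it also implies \textup{(KS)}.
\end{prop}
\begin{proof}
Let $(x_n)_n$ be as in (F), with upper frame bound $B$ and Gram matrix $G$. Then $T=(G-E(G))/B$ is admissible. An $(r,\delta/2B)$-paving of $T$ satisfies $\frac\delta2h_c^2\le h_cGh_c\le Bh_c^2$. Since $\delta h_c^2\le h_cE(G)h_c\le Bh_c^2$, each $(x_nh_{c,n})_n$ is a Riesz sequence with bounds $\delta/2B$ and $B/\delta$.

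Let $\A$ be commutative, and let a state $\psi$ extend a character $\varphi$ of $\D(\A)$. Then $\D(\A)$ lies in the multiplicative domain of $\psi$. An $(r,\eps)$-paving of an admissible $T$ gives $|\psi(T)|\varphi(h_c)^2\le\eps\varphi(h_c)^2$ for all $c$, whence $|\psi(T)|\le\eps$. So $\psi$ vanishes on all admissible operators, and $\psi=\varphi\circ E$.
\end{proof}

All our negative results come from one kind of obstruction.

\begin{definition}
An admissible $T\in M_N(M(\A))$ is \emph{$(r,\tau)$-resistant} if the spectrum of $\sum_{c=1}^rh_c(I-T)h_c$ meets $[0,\tau]$ for all positive diagonal $h_1,\dots,h_r$ with $\sum_ch_c^2\le I$.
\end{definition}

\begin{prop}\label{negative}
Suppose that for each $r$ there is an $(r,1/r)$-resistant matrix $T_r$ over $M(\A)$. Then $\A$ has none of the properties \textup{(KS)}, \textup{(P)}, \textup{(F)}.
\end{prop}
\begin{proof}
Put $T=\bigoplus_rT_r$. We claim that no $\eps<1$ and no finite family of positive $h_c\in\D(\A)$ satisfy
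\begin{equation}\label{weak}
\sum_ch_c^2\text{ is invertible},\qquad h_cTh_c\le\eps h_c^2\quad\forall c.
\end{equation}
Otherwise, after scaling, $\delta I\le\sum_ch_c^2\le I$ for some $\delta>0$. Then $\sum_ch_c(I-T)h_c\ge(1-\eps)\delta I$, which is false on the summand $T_r$ for large $r$.

So (P) fails. A splitting of \eqref{frameT} into Riesz sequences with lower bound $A$, restricted to the vectors $x_n^-$, would give $h_c(I-T)h_c\ge Ah_c^2$. So (F) fails.

Finally assume (KS), and let $\varphi$ be a pure state of $\D(\A)$. By the Hahn--Banach theorem, some state extension of $\varphi$ takes at $T$ the value $\inf\{\varphi(g):g=g^*\in\D(\A),\ g\ge T\}$. By uniqueness this value is $\varphi(E(T))=0$. Choose such a $g$ with $\varphi(g)<\frac12$, and put $h_\varphi=(\frac12I-g)_+$. Then $\varphi(h_\varphi^2)>0$ and $h_\varphi Th_\varphi\le h_\varphi gh_\varphi\le\frac12h_\varphi^2$. Every proper left ideal of $\D(\A)$ lies in the left kernel of a pure state. Hence finitely many $h_\varphi$ generate $\D(\A)$ as a left ideal, and these satisfy \eqref{weak}. This is a contradiction.
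\end{proof}

\section{Paving continuous families of matrices}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{param}
There is an absolute constant $C$ with the following property. Let $\Omega$ be compact with $\dim\Omega\le d$, and let $T\in M_N(C(\Omega))$ be admissible. Let $0<\eps<1$, $m\in\mathbb N$ and $r\ge Cm\eps^{-6}$. Then there are continuous functions $q_{ic}:\Omega\to[0,1]$, $1\le i\le N$, $1\le c\le r$, such that for every $t\in\Omega$:
\begin{itemize}
\item[(a)] for each $c$, the principal submatrix of $T(t)$ on $\{i:q_{ic}(t)>0\}$ has norm at most $\eps$;
\item[(b)] $\sum_cq_{ic}(t)\le1$ for all $i$, with equality for all but at most $d/m$ indices $i$.
\end{itemize}
\end{theorem}

We begin by defining the potential. Put $\eta=10^{-7}$ and $C=4\cdot10^6\eta^{-4}$. Fix smooth real functions $\sigma$ and $\chi$ on $\mathbb R$ such that
\begin{itemize}
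\item $\sigma$ is odd, concave on $[0,\infty)$ and equal to $1$ on $[1,\infty)$, and $0<\sigma'\le2$ on $[0,1)$;
\item $\chi$ is even, non-increasing on $[0,\infty)$ and equal to $1$ on $[0,2]$, and $\chi(s)=0$ exactly when $|s|\ge3$.
\end{itemize}
For $t\in\Omega$ and $u=(u_{ic})\in\mathbb R^{N\times r}$ let
$$
D_c=\diag(\sigma(u_{1c}),\dots,\sigma(u_{Nc})),\qquad W_c=\eps^{-1}D_cT(t)D_c.
$$
On the open set $\mathcal O=\{(t,u):\|W_c\|<1\text{ for all }c\}$ put $K_c^\pm=(I\mp W_c)^{-1}-I$ and
$$
\varphi_i=\sum_c(K_c^++K_c^-)_{ii}=2\sum_c\big(W_c^2(I-W_c^2)^{-1}\big)_{ii}\ge0,
$$
$$
\psi_i=\eta\sum_c|u_{ic}|^3,\qquad\chi_i=\prod_c\chi(u_{ic}).
$$
For constants $\rho,\lambda>0$ define
\begin{equation}\label{potential}
F(t,u)=\rho\sum_{i=1}^N\varphi_i+\sum_{i=1}^N\chi_i\exp\big(\lambda(m+\varphi_i-\psi_i)\big).
\end{equation}
The index $i$ will be put in class $c$ when $|u_{ic}|>1$. The first sum keeps $\|W_c\|<1$. The second forces every unassigned index to have many non-zero coordinates. All derivatives below are taken in $u$. The functions $F$, $\nabla F$ and $\nabla^2F$ are continuous on $\mathcal O$.

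Let $u^0$ have all coordinates equal to $s_0=\eta\eps^2/100$. At $(t,u^0)$ we have $\|W_c\|\le4s_0^2/\eps\le\frac12$, so
$$
\varphi_i\le43\,rs_0^4\eps^{-2}\le\tfrac12\psi_i,\qquad\psi_i=\eta rs_0^3\ge4m.
$$
Thus $m+\varphi_i-\psi_i\le-1$. We fix $\lambda$ so large and $\rho$ so small that
\begin{equation}\label{start}
F(t,u^0)<\tfrac12,\quad\forall t\in\Omega.
\end{equation}
Since $\sigma'$ vanishes outside $(-1,1)$, we also have
\begin{equation}\label{outward}
|u_{ic}|\ge1\ \Longrightarrow\ u_{ic}\frac{\partial F}{\partial u_{ic}}\le0.
\end{equation}
Here the inequality is strict if $\chi_i>0$, and it is an equality if $|u_{ic}|\ge3$.

The central step is the following estimate of the Morse index.

\begin{lemma}\label{index}
Let $(t,u)\in\mathcal O$ satisfy $F\le1$ and $\nabla F=0$, and put $J=\{i:\max_c|u_{ic}|<3\}$. Then $|u_{ic}|<1$ for all $i\in J$ and all $c$. Moreover, $\nabla^2F$ is negative definite on a subspace of dimension at least $2m|J|$ whose vectors are supported on $J\times\{1,\dots,r\}$.
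\end{lemma}
\begin{proof}
The first assertion follows from \eqref{outward}. Assume $J\ne\emptyset$, and put
$$\Pi=\{(i,c):i\in J,\ u_{ic}\ne0\},\qquad f=|\Pi|.$$
For $i\in J$ we have $\chi_i=1$, so $F\le1$ gives $m+\varphi_i\le\psi_i$. Summing over $J$,
\begin{equation}\label{count}
m|J|+\sum_{i\in J}\varphi_i\le\eta f.
\end{equation}

\emph{Coordinates.} We vary only the coordinates in $\Pi$. For small $\xi\in\mathbb R^\Pi$ define $u(\xi)$ near $u$ by
$$\sigma(u_p(\xi))=(1+\xi_p)^{1/2}\sigma(u_p),\quad p\in\Pi.$$
This is a local change of variables, because $0<|u_p|<1$. As $u$ is a critical point, it suffices to study the Hessian in $\xi$ at $0$. The factors $\chi_i$ do not depend on $\xi$.

Put $\nu_i=\lambda\chi_i\exp(\lambda(m+\varphi_i-\psi_i))$, evaluated at $\xi=0$, and $\mu_i=\rho+\nu_i$. The function
$$\mathcal L(\xi)=\sum_i\mu_i\varphi_i-\sum_i\nu_i\psi_i$$
has the same differential at $0$ as $F$, namely zero. The Hessians of $\mathcal L$ and $F$ agree on
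$$V_0=\{\xi:d(\varphi_i-\psi_i)(\xi)=0\ \ \forall i\in J\},\qquad\operatorname{codim}V_0\le|J|.$$

\emph{Expansion.} Fix $c$ and a sign, and write $W=\pm W_c$ and $K=K_c^\pm$. Let $\Xi=\diag(\xi_i)$, where $\xi_i=\xi_{(i,c)}$ if $(i,c)\in\Pi$ and $\xi_i=0$ otherwise. Put
$$P=K\diag(\mu_i)K\ge0,\qquad\Gamma=K-W=W^2(I-W)^{-1}\ge\tfrac12W^2.$$
Since $W$ has zero diagonal,
\begin{equation}\label{diagK}
K_{ii}=\Gamma_{ii}\ge\tfrac12\sum_j|W_{ij}|^2.
\end{equation}
The variation replaces $W$ by $(I+\Xi)^{1/2}W(I+\Xi)^{1/2}$. Hence it replaces $K$ by $(I+\Xi)^{1/2}K(I-\Xi K)^{-1}(I+\Xi)^{1/2}$, and $K_{ii}$ by
$$(1+\xi_i)(K+K\Xi K+K\Xi K\Xi K)_{ii}+O(\|\xi\|^3).$$
So $\sum_i\mu_iK_{ii}$ has linear part $\sum_i(\mu_iK_{ii}+P_{ii})\xi_i$ and quadratic part
$$Q(\xi)=\sum_i\mu_i\xi_i(K\Xi K)_{ii}+\tr(P\Xi K\Xi).$$
For $p=(i,c)\in\Pi$ let $\omega_p$ be the sum of $\mu_iK_{ii}+P_{ii}$ over the two signs.

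Next consider $g_p(\xi_p)=\nu_i\eta|u_p(\xi)|^3$. Let $v$ be the inverse of $\sigma$ on $[0,1)$, and let $s=|\sigma(u_p)|$. The function $v$ is convex and $v(0)=0$, so $v''(s)\ge0$ and $sv'(s)\ge v(s)$. Evaluating $v$ and its derivatives at $s$, we find
$$
g_p'(0)=\tfrac32\nu_i\eta\,sv^2v'>0,\qquad
g_p''(0)=\tfrac14\nu_i\eta\big(6s^2vv'^2+3s^2v^2v''-3sv^2v'\big)\ge\tfrac12g_p'(0).
$$
The equation $d\mathcal L=0$ says that $g_p'(0)=\omega_p$. In particular $\omega_p>0$. In the variables $\zeta_p=\sqrt{\omega_p}\,\xi_p$, the quadratic part of $\mathcal L$ is therefore at most
\begin{equation}\label{quadratic}
\sum_{c,\pm}Q(\xi)-\tfrac14\|\zeta\|^2.
\end{equation}

\emph{Decomposition of $Q$.} Put
$$
Q_0(\xi)=\operatorname{Re}\sum_{i,j}(\mu_iK_{ij}+P_{ij})W_{ji}\,\xi_i\xi_j,\qquad Q_1(\xi)=\tr(P\Xi\Gamma\Xi)\ge0.
$$
Substituting $K=W+\Gamma$ gives $Q=Q_0+Q_1+\operatorname{Re}\sum_i\mu_i\xi_i(K\Xi\Gamma)_{ii}$. The Cauchy--Schwarz inequality for $\Gamma$ gives $|(K\Xi\Gamma)_{ii}|^2\le K_{ii}(K\Xi\Gamma\Xi K)_{ii}$, and we have $\sum_i\mu_i(K\Xi\Gamma\Xi K)_{ii}=Q_1$. Using $ab\le a^2/16+4b^2$ we obtain
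$$Q\le Q_0+5Q_1+\tfrac1{16}\sum_i\mu_iK_{ii}\xi_i^2.$$
Let $S_0$ and $S_1$ be the real symmetric $f\times f$ matrices of the forms $\sum_{c,\pm}Q_0$ and $\sum_{c,\pm}Q_1$ in the variables $\zeta$. Then \eqref{quadratic} is at most
\begin{equation}\label{final}
\la S_0\zeta,\zeta\ra+5\la S_1\zeta,\zeta\ra-\tfrac3{16}\|\zeta\|^2.
\end{equation}

\emph{The matrix $S_1$.} It is positive semidefinite. The coefficient of $\xi_i^2$ in $Q_1$ is $P_{ii}K_{ii}\le\omega_{(i,c)}K_{ii}$, so $\tr S_1\le\sum_{i\in J}\varphi_i$. Hence $\la S_1\zeta,\zeta\ra\le\|\zeta\|^2/80$ on a subspace $V_1$ of codimension at most $80\sum_{i\in J}\varphi_i$.

\emph{The matrix $S_0$.} It has zero diagonal, since $W$ does. Fix $c$ and a sign, let $i,j$ run over the $f_c$ indices with $(i,c)\in\Pi$, and write $\omega_i=\omega_{(i,c)}$. From $\mu_i|K_{ij}|^2\le P_{jj}\le\omega_j$ and \eqref{diagK} we get
$$
\sum_{i,j}\frac{\mu_i^2|K_{ij}|^2|W_{ji}|^2}{\omega_i\omega_j}\le\sum_i\frac{\mu_i}{\omega_i}\sum_j|W_{ij}|^2\le\sum_i\frac{2\mu_iK_{ii}}{\omega_i}\le2f_c.
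$$
From $|P_{ij}|^2\le P_{ii}P_{jj}\le\omega_i\omega_j$ and $\|W\|<1$ we get
$$\sum_{i,j}\frac{|P_{ij}|^2|W_{ji}|^2}{\omega_i\omega_j}\le f_c.$$
Different values of $c$ involve disjoint sets of variables. So the Hilbert--Schmidt norm of $S_0$ is at most $2(\sqrt2+1)\sqrt f<5\sqrt f$.

Let $n$ be the number of eigenvalues of $S_0$ not exceeding $\frac1{16}$. Their sum has modulus at most $5\sqrt{nf}$. Since $\tr S_0=0$, it follows that $(f-n)/16\le5\sqrt{nf}$. Either $n\ge f/2$ or $f/32\le5\sqrt{nf}$, and in both cases $n\ge f/25600$. Let $V_2$ be the span of the corresponding eigenvectors.

On $V_0\cap V_1\cap V_2$ the form \eqref{final} is at most $-\|\zeta\|^2/16$. By \eqref{count}, this intersection has dimension at least
\[
\frac f{25600}-80\sum_{i\in J}\varphi_i-|J|\ge\Big(\frac1{25600}-80\eta\Big)f\ge2\eta f\ge2m|J|.\qedhere
\]
\end{proof}

To choose descent directions continuously we use a general position argument of the kind found in \cite{DD}.

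\begin{lemma}\label{select}
Let $\Omega$ be compact with $\dim\Omega\le d$, and let $\Omega'\subseteq\Omega$ be closed. Let $R:\Omega\to M_n(\mathbb R)$ be continuous, with rank at least $d+1$ on $\Omega'$. Then there is a continuous $y:\Omega\to\mathbb R^n$ such that $y(t)$ lies in the range of $R(t)$, $\|y\|\le1$ on $\Omega$, and $\|y\|=1$ on $\Omega'$.
\end{lemma}
\begin{proof}
We may assume $\Omega'\neq\emptyset$. Write $\Omega'$ as a finite union of closed sets $\Omega_j$ such that some $d+1$ rows of $R$, forming a matrix $R_j$, are independent throughout $\Omega_j$. The bounded linear map
$$C(\Omega,\mathbb R^n)\to C(\Omega_j,\mathbb R^{d+1}),\qquad z\mapsto R_jz|_{\Omega_j},$$
is onto, by Tietze's theorem and because $R_j$ has a continuous right inverse. So it is open. By (D1), the maps $z$ for which $R_jz$ has no zero on $\Omega_j$ form a dense open set. Take $z$ in all of these sets, and put $y=Rz/\max\{\|Rz\|,\min_{\Omega'}\|Rz\|\}$.
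\end{proof}

\begin{proof}[Proof of Theorem~\ref{param}]
Let
$$\mathcal K=\{(t,u)\in\mathcal O:F(t,u)\le1,\ |u_{ic}|\le4\text{ for all }i,c\}.$$
The first sum in \eqref{potential} keeps $\|W_c\|$ away from $1$ on $\mathcal K$, so $\mathcal K$ is compact. Choose $0<\ell\le1$ such that the compact set $\mathcal K'=\{(t,u+v):(t,u)\in\mathcal K,\ \|v\|\le\ell\}$ lies in $\mathcal O$. Let $\Lambda\ge1$ bound $\|\nabla F\|$ and $\|\nabla^2F\|$ on $\mathcal K'$.

Let $\mathcal U$ be the closed set of those $(t,u)\in\mathcal K$ for which more than $d/m$ indices $i$ satisfy $\max_c|u_{ic}|\le2$. We shall construct a continuous map $t\mapsto u(t)$ whose graph lies in $\mathcal K\setminus\mathcal U$.

Fix a continuous $\vartheta:\mathbb R\to[0,1]$ which equals $1$ on $[-1,1]$ and $0$ outside $(-2,2)$. Put $\Theta=\diag(\vartheta(u_{ic}))$ and $H=\Theta(\nabla^2F)\Theta$. At a critical point in $\mathcal U$ we have $m|J|\ge d+1$, so by Lemma~\ref{index} the matrix $H$ has at least $d+2$ negative eigenvalues. By compactness there are $\alpha,\beta>0$ such that $H$ has at least $d+2$ eigenvalues below $-2\alpha$ at each point of $\mathcal U$ where $\|\nabla F\|\le\beta$. Choose $0<\gamma\le\ell$ so that
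$$\|\nabla^2F(t,u+v)-\nabla^2F(t,u)\|\le\alpha/2\quad\text{for }(t,u)\in\mathcal K,\ \|v\|\le\gamma.$$
Put $\tau=\ell/\Lambda$, $\delta=\min\{\tau\beta^2/8,\alpha\gamma^2/4\}$ and $n_0=\lceil1/\delta\rceil$. Finally, take $L$ so large that $\delta'=\gamma\sqrt{\Lambda/L}$ satisfies $n_0\delta'<\frac12$.

Starting from the constant map $u^0$, we perform $n_0$ rounds of two steps each. Suppose $u$ is continuous with graph in $\mathcal K$. The first step is $u'=u-\tau\nabla F(t,u)$. It satisfies
\begin{equation}\label{step1}
F(t,u')\le F(t,u)-\tfrac\tau2\|\nabla F(t,u)\|^2,\qquad\|\nabla F(t,u')\|\le2\|\nabla F(t,u)\|.
\end{equation}

For the second step, evaluate $\Theta$, $H$ and $g=\Theta\nabla F$ at $(t,u'(t))$, and put
$$R=(-H-Lgg^*-\alpha I)_+.$$
Let $\Omega'$ be the closed set of those $t$ for which $(t,u'(t))\in\mathcal U$ and $\|\nabla F(t,u'(t))\|\le\beta$. Since $gg^*$ has rank at most one, $R$ has rank at least $d+1$ on $\Omega'$. Let $y$ be given by Lemma~\ref{select}. Then on all of $\Omega$
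$$\la Hy,y\ra+L\la g,y\ra^2\le-\alpha\|y\|^2.$$
In particular $\la Hy,y\ra\le-\alpha\|y\|^2$ and $|\la g,y\ra|\le\sqrt{\Lambda/L}$. Put $u''=u'+\gamma\Theta y$. By Taylor's formula,
\begin{equation}\label{step2}
F(t,u'')\le F(t,u')+\delta'-\tfrac14\alpha\gamma^2\|y\|^2.
\end{equation}

By \eqref{start}, \eqref{step1} and \eqref{step2}, we have $F<1$ during all $n_0$ rounds. Each step has length at most $\ell\le 1$ and does not change coordinates of modulus at least $3$. So all the graphs remain in $\mathcal K$, and the construction is legitimate.

By \eqref{outward} and the definition of $\Theta$, neither step decreases the modulus of a coordinate with $|u_{ic}|>2$. Thus, if the final point over $t$ lies in $\mathcal U$, so did all the earlier ones. In that case every round lowered $F(t,\cdot)$ by at least $\delta-\delta'$. Indeed, this follows from \eqref{step2} if $t\in\Omega'$, and otherwise from \eqref{step1}, since then $\|\nabla F(t,u)\|>\beta/2$. The final value would be less than $\frac12-n_0\delta+\frac12\le0$, which is impossible.

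So the final map $u$ has its graph in $\mathcal K\setminus\mathcal U$. Put
$$\tilde q_{ic}=1-\vartheta(u_{ic}),\qquad q_{ic}=\frac{\tilde q_{ic}}{\max\{1,\sum_{c'}\tilde q_{ic'}\}}.$$
If $\max_c|u_{ic}|>2$, then $\sum_cq_{ic}=1$. This proves (b). If $q_{ic}>0$, then $\sigma(u_{ic})=\pm1$. So the submatrix in (a) is unitarily equivalent to a principal submatrix of $\eps W_c$, and its norm is less than $\eps$.
\end{proof}

\begin{remark}
When $\Omega$ is a point, Theorem~\ref{param} is the classical paving theorem, which we have not used. In that case it suffices to apply Lemma~\ref{index} at a minimum of $F$. We have not optimized the dependence on $\eps$; for a single matrix the best order is $\eps^{-2}$ \cite{RS}. The order $d/m$ in (b) is best possible by Remark~\ref{optimal}(c).
\end{remark}

\section{Paving numbers and covering dimension}

We now have to cover the indices left out by Theorem~\ref{param}. With coefficients in $M_k$, a small proportion of each block can be recovered by working in several bases at once. For this we need a standard uncertainty principle of Kashin type (compare \cite{LV}).

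\begin{lemma}\label{bases}
For each $L\in\mathbb N$ there is $\theta>0$ with the following property. For every $k$ there are orthonormal bases $\mathcal B_1,\dots,\mathcal B_L$ of $\mathbb C^k$ and an integer $s\ge\theta k/2$ such that
$$0\le\delta_v\le1,\quad\sum_v\delta_v\le s\quad\Longrightarrow\quad\sum_v\delta_vvv^*\le2I.$$
Here $v$ runs over the disjoint union of the bases.
\end{lemma}
\begin{proof}
Choose $\theta\le\frac12$ with $2\theta\log(243L/\theta)<1/(8L^2)$. If $\theta k<1$, take $s=1$ and any bases. Otherwise put $s=\lfloor\theta k\rfloor$ and take the columns of independent Haar unitaries $U_1,\dots,U_L$. For $a\ne b$ and unit vectors $z,z'$,
$$\mathbb P\Big(|\la U_az,U_bz'\ra|>\frac1{2L}\Big)=\Big(1-\frac1{4L^2}\Big)^{k-1}\le\exp\Big(-\frac k{8L^2}\Big).$$
The unit sphere of each $s$-dimensional coordinate subspace has a $\frac14$-net of at most $81^s$ points. The number of quadruples $(a,b,z,z')$ with $z,z'$ in these nets is at most $L^2\binom ks^281^{2s}\le(243L/\theta)^{2\theta k}$. So with positive probability none of the above events occurs for these quadruples. Then every $s\times s$ submatrix of every $U_a^*U_b$, $a\ne b$, has norm at most $1/L$. Hence any set of at most $s$ of our vectors has a Gram matrix of norm at most $2$. This proves the assertion for $\delta_v\in\{0,1\}$, and the general case follows by convexity.
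\end{proof}

\begin{prop}\label{upper}
Let $\A=M_k(C(\Omega))$, where $\Omega$ is compact and $\dim\Omega\le d<\infty$. Then $r_\A(\eps)\le C_\eps(1+\sqrt{d/k})$, where $C_\eps$ depends only on $\eps$.
\end{prop}
\begin{proof}
Let $\eps\le\frac12$, and let $T\in M_N(\A)$ be admissible. It is enough to construct a paving with constant $3\eps$. Put $L=\lceil2/\eps\rceil$ and take $\theta$, $s$, $\mathcal B_a$ from Lemma~\ref{bases}. Put $m=1+\lfloor\sqrt{d/k}\rfloor$ and $r=\lceil Cm\eps^{-6}\rceil$.

For each $a$, use $\mathcal B_a$ in every summand of $(\mathbb C^k)^N$. Then $T$ becomes an admissible $Nk\times Nk$ matrix over $C(\Omega)$. Theorem~\ref{param} gives functions $q_{(i,v),c}$, $v\in\mathcal B_a$. With $v$ running over all $L$ bases, define
$$\delta_{iv}=1-\sum_cq_{(i,v),c},\qquad\beta_i=\min\Big\{1,\frac1s\sum_v\delta_{iv}\Big\},\qquad\gamma_i=(2\beta_i-1)_+.$$
By Theorem~\ref{param}(b),
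$$\sum_i\beta_i\le\frac{Ld}{ms}\le b:=\frac{2L}\theta\sqrt{\frac dk}.$$
Consider the positive diagonal matrices over $\A$ with entries
\begin{align*}
g^{a,c}_i&=\frac{1-\gamma_i}L\sum_{v\in\mathcal B_a}q_{(i,v),c}\,vv^*,&&1\le a\le L,\ 1\le c\le r,\\
g^j_i&=\gamma_i\,\big(1-|4(\beta_1+\dots+\beta_i)-j|\big)_+\,I_k,&&0\le j\le\lceil4b\rceil.
\end{align*}

Each such matrix $g$ satisfies $|\la T(t)z,z\ra|\le\eps\|z\|^2$ for all $z$ in the range of $g(t)$. For $g^{a,c}$ this is Theorem~\ref{param}(a). For $g^j$, note that $\gamma_i>0$ implies $\beta_i>\frac12$. So at most one entry of $g^j(t)$ is non-zero, and $E(T)=0$ applies.

The sum $S$ of all these matrices has entries
$$S_i=I_k-\frac{1-\gamma_i}L\sum_v\delta_{iv}vv^*.$$
Where $\gamma_i<1$ we have $\sum_v\delta_{iv}<s$. Lemma~\ref{bases} thus gives $(1-\eps)I\le S\le I$, and so $\|S^{-1/2}TS^{-1/2}-T\|\le(1-\eps)^{-1}-1\le2\eps$.

The elements $h=(S^{-1/2}gS^{-1/2})^{1/2}$ form a partition of unity. Pointwise, each vector in the range of $h$ has the form $S^{-1/2}z$ with $z$ in the range of $g$, and
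$$|\la TS^{-1/2}z,S^{-1/2}z\ra|\le3\eps\|z\|^2\le3\eps\|S^{-1/2}z\|^2.$$
This is the required paving, and it has at most $Lr+4b+2$ pieces.
\end{proof}

We turn to the lower bound. The idea is to attach to each partition of unity, continuously, a matrix which it fails to pave, and then to find a fixed point.

Let $\mathcal C_{N,k}$ be the compact convex set of positive $H\in M_N(M_k)$ whose diagonal blocks have norm at most $1$. For $\kappa>0$ and $H\in\mathcal C_{N,k}$ put
$$P=H(H+\kappa I)^{-1},\qquad T_\kappa(H)=P-E(P).$$
The matrix $T_\kappa(H)$ is admissible over $M_k$ and depends continuously on $H$. We have $(I-P)H\le\kappa I$ and $E(P)\le\kappa^{-1}E(H)\le\kappa^{-1}I$. Hence
\begin{equation}\label{trace}
\tr\big((I-T_\kappa(H))H\big)\le r\kappa+\kappa^{-1}\tr H\quad\text{if }\operatorname{rank}H\le r.
\end{equation}

\begin{lemma}\label{lower}
If $\Omega$ is compact and $\dim\Omega\ge2Nkr$, there is an $(r,2\sqrt{r/N})$-resistant $N\times N$ matrix over $M_k(C(\Omega))$.
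\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the set of complex $Nk\times r$ matrices whose $N$ blocks of size $k\times r$ have Hilbert--Schmidt norm at most $1$. It is homeomorphic to a ball of dimension $2Nkr$. Take $Z:\Omega\to\mathcal Z$ as in (D2), and put $T=T_\kappa(ZZ^*)$ with $\kappa=\sqrt{N/r}$.

Let $h_1,\dots,h_r$ be positive and diagonal with $\sum_ch_c^2\le I$. Fix a unit vector $v\in\mathbb C^k$ and put $w=(v,\dots,v)$. The matrix with columns $h_c(t)w$ lies in $\mathcal Z$, so it equals $Z(t)$ for some $t$. At that point \eqref{trace} gives
\[
\sum_c\la(I-T)h_cw,h_cw\ra=\tr\big((I-T)ZZ^*\big)\le r\kappa+\frac N\kappa=2\sqrt{\frac rN}\,\|w\|^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{sharp}
Let $\Omega$ be a non-empty compact space of dimension $d\le\infty$, and let $\A=M_k(C(\Omega))$. Then for $0<\eps<1$
$$\max\Big\{1,\,(1-\eps)\sqrt{\frac d{10k}}\Big\}\le r_\A(\eps)\le C_\eps\Big(1+\sqrt{\frac dk}\Big).$$
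\end{theorem}
\begin{proof}
The upper bound is Proposition~\ref{upper}. Suppose $r=r_\A(\eps)$ is finite, and put $N=\lfloor4r(1-\eps)^{-2}\rfloor+1$. An $(r,\eps)$-paving satisfies $\sum_ch_c(I-T)h_c\ge(1-\eps)I$, and $1-\eps>2\sqrt{r/N}$. By Lemma~\ref{lower} we must have $d<2Nkr\le10kr^2(1-\eps)^{-2}$.
\end{proof}

We can now settle the commutative case, including outer frames.

\begin{theorem}\label{main}
Let $\Omega$ be a $\sigma$-compact, locally compact space and let $\A=C_0(\Omega)$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\dim\Omega<\infty$;
\item[(b)] $\A$ has the Kadison--Singer property \textup{(KS)};
\item[(c)] $\A$ has the paving property \textup{(P)};
\item[(d)] $\A$ has the Feichtinger property \textup{(F)}.
\end{itemize}
If $d=\dim\Omega<\infty$, each frame or outer frame with upper bound $B$ and $\la x_n,x_n\ra\ge\delta e$ splits into at most $4C_{\delta/4B}(1+\sqrt d)$ Riesz sequences with bounds $\delta/2B$ and $B/\delta$.
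\end{theorem}
\begin{proof}
By the countable sum theorem \cite[Chapter~3]{Pe}, $\dim\Omega$ is the supremum of the dimensions of the compact subsets of $\Omega$.

Assume (a), and let $T$ be admissible. Choose a proper continuous function $g:\Omega\to[0,\infty)$. For $j\ge0$ put $f_j=(1-|g-j|)_+$ and $\Omega_j=\{t:|g(t)-j|\le1\}$. By Theorem~\ref{sharp} and Lemma~\ref{infinite}, the restriction of $T$ to the compact set $\Omega_j$ has an $(r,\eps)$-paving $(h^j_c)_c$, where $r\le2C_{\eps/2}(1+\sqrt d)$ does not depend on $j$. At each point at most one $f_j$ of each parity is non-zero, and $\sum_jf_j=1$. So the $2r$ elements
$$\sum_{j\text{ even}}f_j^{1/2}h_c^j,\qquad\sum_{j\text{ odd}}f_j^{1/2}h_c^j$$
of $\D(\A)$ form a $(2r,\eps)$-paving of $T$, as one checks pointwise. This proves (c). Proposition~\ref{positive} and its proof give (b), (d) and the last assertion.

If $\dim\Omega=\infty$, apply Lemma~\ref{lower} with $k=1$ and $N=4r^3$ to a compact subset of large dimension. By Tietze's theorem the map $Z$ in its proof extends to a map $\Omega\to\mathcal Z$. This gives an $(r,1/r)$-resistant matrix over $M(\A)=C_b(\Omega)$ for every $r$. By Proposition~\ref{negative}, (b), (c) and (d) all fail.
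\end{proof}

\begin{remark}\label{optimal}
Lemma~\ref{lower} has three further consequences.

(a) Let $\Omega$ be compact of finite dimension $d$, and let $0<A<1$. Apply \eqref{frameT} to the matrix of Lemma~\ref{lower}, with $r=\lfloor A\sqrt{d/10}\rfloor\ge1$ and $N=\lfloor4r/A^2\rfloor+1$. The resulting Parseval frame does not split into $r$ Riesz sequences with lower bound $A$. So the order $\sqrt d$ in Theorem~\ref{main} is sharp.

(b) Take $\Omega=\mathcal Z$ and $k=1$. A rule which assigns an $(r,\eps)$-paving to each scalar admissible $N\times N$ matrix, continuously in the matrix, must have $r\ge(1-\eps)^2N/4$. Up to a constant, no continuous rule is better than the partition into singletons.

(c) Let $k=1$, $N=\lceil16r(1-\eps)^{-2}\rceil$ and $\dim\Omega=d\ge2Nr$. Put $M=\lfloor d/(2Nr)\rfloor$, apply (D2) to $\mathcal Z^M$, and let $T$ be the direct sum of the $M$ corresponding matrices. Suppose that the $q_{ic}$ satisfy Theorem~\ref{param}(a) and $\sum_cq_{ic}\le1$. The proof of Lemma~\ref{lower}, with $h_c=\diag(q_{ic}^{1/2})$, gives a point at which $(1-\eps)\sum_{i,c}q_{ic}\le2\sqrt{rN}$ in every summand. At that point at least $MN/2\ge d/(8r)$ indices have $\sum_cq_{ic}<1$.
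\end{remark}

\section{Frames over Villadsen algebras}

The bound in Theorem~\ref{sharp} depends only on the ratio $d/k$. It therefore passes to inductive limits in which the dimensions themselves tend to infinity.

We recall the algebras of Villadsen \cite{Vi}, as presented in \cite{ELN}. Let $\Omega$ be a connected compact metrizable space which is \emph{solid}, that is, it contains a Euclidean ball of every finite dimension not exceeding $\dim\Omega$. Connected finite CW-complexes and the Hilbert cube are examples. Let $n_j,l_j\in\mathbb N$ satisfy
$$\gamma=\prod_{j=1}^\infty\frac{n_j}{n_j+l_j}>0.$$
Put $\Omega_1=\Omega$, $k_1=1$, $\Omega_{j+1}=\Omega_j^{n_j}$ and $k_{j+1}=(n_j+l_j)k_j$. The \emph{Villadsen algebra} $\A$ is the inductive limit of $\A_j=M_{k_j}(C(\Omega_j))$ under the maps
$$f\mapsto\diag\big(f\circ\pi_1,\dots,f\circ\pi_{n_j},f(t_{j,1}),\dots,f(t_{j,l_j})\big).$$
Here the $\pi_i$ are the coordinate projections, and the points $t_{j,i}$ are chosen so that $\A$ is simple. By \cite[Theorem~3.4]{ELN}, its radius of comparison is
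\begin{equation}\label{rc}
\rc(\A)=\tfrac12\gamma\dim\Omega\in[0,\infty].
\end{equation}

The fixed vector $w$ of Lemma~\ref{lower} does not suffice here, since a partition of unity from a later stage can move it into the point evaluations. We shall choose $w$ and the point simultaneously, by the following standard combination of the theorems of Brouwer and Borsuk--Ulam.

\begin{lemma}\label{BU}
Let $\mathcal C\subset\mathbb R^b$ be non-empty, compact and convex. Let $\Phi:\mathcal C\times S^n\to\mathcal C$ and $\Psi:\mathcal C\times S^n\to\mathbb R^n$ be continuous, with $\Phi$ even and $\Psi$ odd in the second variable. Then $\Phi(t,w)=t$ and $\Psi(t,w)=0$ for some $(t,w)$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be a closed ball centred at $0$ whose interior contains $\mathcal C$. Extend both maps to $\mathcal B\times S^n$ by retracting $\mathcal B$ onto $\mathcal C$. Let $\Psi_0(w)$ consist of the first $n$ coordinates of $w$. The maps
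$$(t,w)\mapsto\big(t-s\Phi(t,w),\ s\Psi(t,w)+(1-s)\Psi_0(w)\big),\quad0\le s\le1,$$
define sections of a vector bundle of rank $b+n$ over the $(b+n)$-manifold $\mathcal B\times\mathbb RP^n$. None of them vanishes on the boundary. For $s=0$ there is exactly one zero, and it is transversal. By homotopy invariance of the intersection number modulo $2$, there is a zero for $s=1$.
\end{proof}

\begin{theorem}\label{vill}
For a Villadsen algebra $\A$ as above, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\rc(\A)<\infty$;
\item[(b)] $\A$ has the paving property \textup{(P)};
\item[(c)] $\A$ has the Feichtinger property \textup{(F)}.
\end{itemize}
If they hold, then $r_\A(\eps)\le C_{\eps/2}\big(1+\sqrt{2\rc(\A)}\big)$. If they fail, then so does \textup{(KS)}.
\end{theorem}
\begin{proof}
Assume (a). For all large $j$, a given finite admissible matrix $T$ over $\A$ is within $\eps/2$ of an admissible matrix over $\A_j$. An $(r,\eps/2)$-paving of the latter is an $(r,\eps)$-paving of $T$. By \eqref{rc},
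$$\frac{\dim\Omega_j}{k_j}\le\dim\Omega\,\prod_{i<j}\frac{n_i}{n_i+l_i}\longrightarrow2\rc(\A).$$
So Proposition~\ref{upper} gives the stated bound on $r_\A(\eps)$. Lemma~\ref{infinite} and Proposition~\ref{positive} then give (b) and (c).

Now let $\rc(\A)=\infty$, so that $\dim\Omega=\infty$. By Proposition~\ref{negative} it suffices to find an $(r,1/r)$-resistant matrix over $\A$ for each $r$. Choose $j$ with $\prod_{i\ge j}n_i/(n_i+l_i)\ge1-\frac1{4r}$, and put
$$k=k_j,\qquad N=16r^4,\qquad\kappa=2r.$$
Since $\Omega$ is solid, we may regard $\mathcal C=\mathcal C_{N,k}$ as a subset of $\Omega_j$. It is a retract of $\Omega_j$, by Tietze's theorem and convexity. So $T_\kappa$ extends to an admissible $T\in M_N(\A_j)$.

Let $h_1,\dots,h_r$ be positive and diagonal with $\sum_ch_c^2\le I$. The minimum of the spectrum is norm-continuous, so we may assume that their entries lie in some $\A_{j'}$ with $j'>j$. Write $\Omega_{j'}=\Omega_j^M$ and $k_{j'}=(M+M')k$. Then $M'/(M+M')\le\frac1{4r}$. At a point $t=(H_1,\dots,H_M)\in\mathcal C^M$ we have, after a fixed permutation,
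$$T(t)=T_\kappa(H_1)\oplus\dots\oplus T_\kappa(H_M)\oplus T',$$
where $T'$ comes from $M'$ point evaluations. This operator acts on the space $\mathbb C^N\otimes\mathbb C^{M+M'}\otimes\mathbb C^k$ of dimension $n=N(M+M')k$.

For a unit vector $w$ in this space, let $Z(t,w)$ be the $n\times r$ matrix with columns $h_c(t)w$. Divide it into $k\times r$ blocks $Z_{il}$, where $i\le N$ and $l\le M+M'$. Their Hilbert--Schmidt norms satisfy $\sum_{i,l}\|Z_{il}\|_2^2\le1$. Put $b=\sqrt{4r/(NM)}$ and $s=\lfloor b^{-2}\rfloor$, and for $l\le M$ let
$$Y_{il}=\frac{Z_{il}}{\max\{b,\|Z_{il}\|_2\}}.$$
Let $Y_l$ be the $Nk\times r$ matrix with blocks $Y_{1l},\dots,Y_{Nl}$. Then
$$\Phi(t,w)=(Y_1Y_1^*,\dots,Y_MY_M^*)\in\mathcal C^M$$
is continuous and even in $w$. Fix distinct real numbers $\alpha_{il}$, and let $\Psi(t,w)$ consist of the matrices
$$Z_{il}\quad(i\le N,\ l>M),\qquad\sum_{i\le N,\ l\le M}\alpha_{il}^{\,p}\,(Z_{il}-bY_{il})\quad(0\le p<s).$$
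This map is odd in $w$. The number of its real coordinates is $2kr(NM'+s)\le n\le2n-1$. By Lemma~\ref{BU}, applied to the sphere $S^{2n-1}$, there is a point with $\Phi(t,w)=t$ and $\Psi(t,w)=0$.

At most $s$ blocks have $\|Z_{il}\|_2>b$, so at most $s$ of the differences $Z_{il}-bY_{il}$ are non-zero. Since Vandermonde matrices are invertible, $\Psi=0$ forces all of them to vanish. Thus $Z_{il}=bY_{il}$ and $H_l=Y_lY_l^*$ for $l\le M$, while $Z_{il}=0$ for $l>M$. In particular $b^2\sum_l\tr H_l\le1$. Now \eqref{trace} gives
\begin{align*}
\sum_c\la(I-T(t))h_c(t)w,h_c(t)w\ra&=b^2\sum_{l=1}^M\tr\big((I-T_\kappa(H_l))H_l\big)\\
&\le b^2Mr\kappa+\frac1\kappa=\frac1r.
\end{align*}
So $T$ is $(r,1/r)$-resistant over $\A$.
\end{proof}

\begin{example}
For $\Omega=[0,1]^2$ we obtain simple $C^*$-algebras with $0<\rc(\A)<\infty$. They do not have strict comparison, but they have (P) and (F). For $\Omega=[0,1]^{\mathbb N}$ we obtain a simple, separable, unital, nuclear $C^*$-algebra $\A$ and a Parseval frame for $\ell^2(\A)$, with all $\la x_n,x_n\ra$ equal to $e/2$, which does not split into finitely many Riesz sequences.
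\end{example}

\end{document}
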